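\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title{Duality and marginals: a pointwise Blaschke-Santal\'o inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a centrally symmetric convex body $K$, we show that the density of $x\cdot y$ under Lebesgue measure on $K\times K^\circ$ is maximized by ellipsoids at every point. Thus ellipsoids maximize $\int_K\int_{K^\circ}F(x\cdot y)$ for every $F\ge0$. The case $F=1$ is the Blaschke-Santal\'o inequality, and $F(t)=t^2$ is a recently proved conjecture of Ball. Ellipsoids also maximize the norm of the operator with kernel $F(x\cdot y)$, for every bounded complex $F$. Finally, we prove a Blaschke-Santal\'o inequality on Grassmannians.
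\end{abstract}

\maketitle

\section{Introduction}

This note has two purposes. The first is to describe an isometry of $L^2$, built from one-dimensional marginals, which turns the duality between a norm and its dual norm into Euclidean duality. The second is to deduce from it that the Blaschke-Santal\'o inequality for symmetric bodies holds separately on each level set of the pairing $x\cdot y$.

We begin with the classical statement. Throughout, $n\ge2$, $B$ is the Euclidean unit ball of $\R^n$, $K=-K$ is a convex body and $K^\circ=\{y\,;\ x\cdot y\le1,\ \forall x\in K\}$ is its polar. With $v(K):=\vol(K)/\vol(B)$, the Blaschke-Santal\'o inequality reads
\begin{equation}\label{eq:BS}
P(K):=v(K)\,v(K^\circ)\le1 .
\end{equation}
Its functional form, due to Ball~\cite{Ball}, is $\int f\int f^\circ\le(2\pi)^n$, where $f=e^{-\phi}$ is even and log-concave, $f^\circ=e^{-\phi^*}$, and $\phi^*$ is the Legendre transform of $\phi$.

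The volume product is the simplest member of a large family of linear invariants, namely the integrals of $F(x\cdot y)$ over $K\times K^\circ$. In 1986 Ball~\cite{Ball} conjectured that ellipsoids are maximizers for $F(t)=t^2$, which implies~\eqref{eq:BS}, and he proved this for unconditional bodies (see~\cite{HL} for unconditional functions). The conjecture was settled only recently, by B\"or\"oczky, Patsalos and Saroglou~\cite{BPS}. Faifman~\cite{Fai} treated all even moments of unconditional bodies, in connection with a conjecture on volumes in Funk geometry. For general symmetric bodies, the second moment seems to be the only positive moment covered in the literature. Our main result (Theorem~\ref{th:main}) is that
\begin{equation}\label{eq:main}
\int_K\int_{K^\circ}F(x\cdot y)\,dy\,dx\ \le\ \sqrt{P(K)}\int_B\int_BF(x\cdot y)\,dy\,dx
\end{equation}
for \emph{every} Borel function $F\ge0$. No monotonicity or convexity of $F$ is needed. Taking $F=1$ gives~\eqref{eq:BS}, so the factor $\sqrt{P(K)}$ may then be dropped. We also compare operator norms (Theorem~\ref{th:op}), where $F$ may oscillate. In that setting $F(t)=e^{ict}$ gives an uncertainty principle for polar pairs.

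Our starting point is the work of Cordero-Erausquin, Gozlan, Nakamura and Tsuji~\cite{CGNT}, which follows~\cite{NT}. They derive the functional form of~\eqref{eq:BS} from a commutation property between duality and a linear operation, the Heat flow, combined with one linearly invariant $L^2$ inequality. They propose to study other linear invariants in the same spirit. We keep this scheme but change the linear operation, and the $L^2$ input becomes Plancherel's identity.

Here we owe the basic idea to Bianchi and Kelly~\cite{BK}. They proved~\eqref{eq:BS} by restricting the Fourier transform of $1_K$ to lines through the origin and solving an extremal problem of Paley-Wiener type on each line. We use this restriction as an isometry acting on all functions, and we exploit that it commutes with dilations and respects all the dilates of $K$ at once. On a logarithmic scale it is therefore a convolution on the half-line, to which an energy estimate applies on every interval $[0,\tau]$. This is what produces a pointwise bound from an $L^2$ identity.

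\section{Marginals and polarity}

Let $\sigma$ be the uniform probability on $S^{n-1}$, $\|\cdot\|_K$ the gauge of $K$, and $h_K=\|\cdot\|_{K^\circ}$ its support function. Let $\mu$ be the measure on $\partial K^\circ$ which is the image of $h_K^{-n}d\sigma$ under $\theta\mapsto\theta/h_K(\theta)$. It is even, has full support and total mass $v(K^\circ)$, and
\begin{equation}\label{eq:polar}
\int_{\R^n}g=n\,\vol(B)\int_{\partial K^\circ}\int_0^\infty g(ry)\,r^{n-1}\,dr\,d\mu(y).
\end{equation}
We write $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. For $f\in L^1(\R^n)$ and $y\neq0$, the \emph{marginal} $R_yf$ is the density of the image of $f(x)\,dx$ under $x\mapsto x\cdot y$. Its Fourier transform is $r\mapsto\hat f(ry)$.

Let $f\in L^2(\R^n)$, with even and odd parts $f^+$ and $f^-$. For $y\in\partial K^\circ$ we define a new function $f_y$ on $\R^n$ by
\begin{equation}\label{eq:def}
\widehat{f_y}(r\theta):=\widehat{f^+}(ry)+\sqrt n\,\theta_1\,\widehat{f^-}(ry),\qquad r\in\R,\ \theta\in S^{n-1}.
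\end{equation}
When $f$ is even, $f_y$ is just the radial function whose marginal in every unit direction is $R_yf$. The map $f\mapsto f_y$ is linear and commutes with the dilations $f\mapsto f(\cdot/\lambda)$. Its relation to duality is as follows. The radial extension of entire functions used in the proof is classical, see e.g.~\cite{HV}.

\begin{proposition}\label{prop:iso}
Let $f\in L^2(\R^n)$. For every Borel function $b:(0,\infty)\to[0,\infty]$,
\begin{equation}\label{eq:weight}
\iint b(|\xi|)\,|\widehat{f_y}(\xi)|^2\,d\xi\,d\mu(y)=\int b(\|\xi\|_{K^\circ})\,|\hat f(\xi)|^2\,d\xi .
\end{equation}
In particular $f_y\in L^2(\R^n)$ for $\mu$-almost every $y$, and
\begin{equation}\label{eq:iso}
\int\|f_y\|_2^2\,d\mu(y)=\|f\|_2^2 .
\end{equation}
If $f$ vanishes outside $\lambda K$, then for almost every $y$ the function $f_y$ vanishes outside $\lambda B$, and
\begin{equation}\label{eq:marg}
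R_\theta f_y=R_yf^++\sqrt n\,\theta_1R_yf^-,\qquad\forall\theta\in S^{n-1}.
\end{equation}
\end{proposition}

\begin{proof}
Since $1$ and $\sqrt n\,\theta_1$ are orthonormal in $L^2(\sigma)$,
$$\int|\widehat{f_y}(r\theta)|^2d\sigma(\theta)=|\widehat{f^+}(ry)|^2+|\widehat{f^-}(ry)|^2=\tfrac12\big(|\hat f(ry)|^2+|\hat f(-ry)|^2\big).$$
Then~\eqref{eq:weight} follows from~\eqref{eq:polar}, because $\mu$ is even. For $b=1$, Plancherel's identity gives~\eqref{eq:iso}.

Assume that $f$ vanishes outside $\lambda K$, so that $|x\cdot y|\le\lambda$ on its support. We can write~\eqref{eq:def} as
$$\widehat{f_y}(\xi)=\int f(x)\Big(\cos(\zeta\,x\cdot y)-i\sqrt n\,\xi_1\frac{\sin(\zeta\,x\cdot y)}{\zeta}\Big)dx,\qquad\zeta^2=\xi_1^2+\dots+\xi_n^2 .$$
The integrand is even in $\zeta$, so this formula defines an entire function of $\xi\in\C^n$. Moreover
$$2({\rm Im}\,\zeta)^2=|\zeta^2|-{\rm Re}\,\zeta^2\le|\xi|^2-|{\rm Re}\,\xi|^2+|{\rm Im}\,\xi|^2=2|{\rm Im}\,\xi|^2 .$$
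Hence $|\widehat{f_y}(\xi)|\le\|f\|_1(1+\sqrt n\,\lambda|\xi|)\,e^{\lambda|{\rm Im}\,\xi|}$, and by the Paley-Wiener-Schwartz theorem $f_y$ is supported in $\lambda B$. It is thus integrable whenever it is in $L^2$, and the two sides of~\eqref{eq:marg} have the same Fourier transform.
\end{proof}

In the rest of this section we take $f=1_K$, and we write
$$m_y:=R_y1_K,\qquad (1_K)_y(x)=\varphi_y(|x|).$$
The function $m_y$ is even, continuous on $(-1,1)$ and zero outside $[-1,1]$. For $K=B$ it equals $m_B(t)=\vol_{n-1}(B^{n-1})(1-t^2)^{(n-1)/2}$. The profile $\varphi_y$ vanishes on $(1,\infty)$, but it need not be positive.

We now pass to a logarithmic scale. For functions on $(0,\infty)$, put $(g*h)(u)=\int_0^ug(u-s)h(s)\,ds$, so that $1*g$ is the primitive of $g$. Set
$$a_y(u):=e^{-nu/2}\varphi_y(e^{-u}),\qquad\omega(u):=e^{-nu/2},\qquad\kappa(u):=e^{(\frac n2-1)u}(1-e^{-2u})^{\frac{n-3}2}.$$
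Then $a_y\in L^2(0,\infty)$ for almost every $y$, and $a_y=\omega$ when $K=B$. By~\eqref{eq:marg}, $m_y$ is the marginal of the radial function $\varphi_y(|\cdot|)$. With $c_n=(n-1)\vol_{n-1}(B^{n-1})$ and $t=e^{-u}$, this says that
\begin{equation}\label{eq:abel}
m_y(t)=c_n\int_t^1\varphi_y(r)\,(r^2-t^2)^{\frac{n-3}2}\,r\,dr=c_n\,t^{\frac n2-1}\,(\kappa*a_y)(u).
\end{equation}
For $n\ge3$ both sides are continuous, so~\eqref{eq:abel} holds at every $t\in(0,1)$. We shall need the following elementary fact, which is checked in the Appendix.

\begin{fact}\label{fact}
Let $q=\kappa$ if $n\ge4$, and $q=\omega*\kappa$ if $n=3$. Then $\Phi:=q*\omega$ is smooth on $(0,\infty)$, with $\Phi(0^+)=\Phi'(0^+)=0$ and $\Phi''\ge0$.
\end{fact}

Here is the key estimate. It compares $K$ with the ball at each scale $u$ separately.

\begin{proposition}\label{prop:key}
Let $n\ge3$ and let $q$ be as in Fact~\ref{fact}. Then, for every $u>0$,
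$$\Big(\int|(q*a_y)(u)|^2\,d\mu(y)\Big)^{1/2}\le\sqrt{v(K)}\;(q*\omega)(u).$$
\end{proposition}

\begin{proof}
Fix $\tau>0$ and put $\varepsilon=e^{-\tau}$. We apply Proposition~\ref{prop:iso} to the function $g$ equal to $\|x\|_K^{-n/2}$ on $K\setminus\varepsilon K$ and to $0$ elsewhere. It satisfies $\|g\|_2^2=n\,\vol(K)\,\tau$, and it is a superposition of dilates of $1_K$:
$$g=1_K+\frac n2\int_\varepsilon^1\lambda^{-n/2}\,1_{\lambda K}\,\frac{d\lambda}\lambda-\varepsilon^{-n/2}\,1_{\varepsilon K}.$$
Therefore $g_y$ is the same superposition of dilates of $\varphi_y(|\cdot|)$. Since $\varphi_y$ vanishes on $(1,\infty)$, for $|x|=r=e^{-s}\in(\varepsilon,1)$ we get
$$r^{n/2}g_y(x)=r^{n/2}\varphi_y(r)+\frac n2\int_r^1\Big(\frac r\lambda\Big)^{n/2}\varphi_y\Big(\frac r\lambda\Big)\frac{d\lambda}\lambda=b_y(s),\qquad\text{where }\ b_y:=a_y+\frac n2\,(1*a_y).$$
Note that $b_y$ does not depend on $\tau$. We have $\|g_y\|_2^2\ge n\,\vol(B)\int_0^\tau|b_y|^2$, so~\eqref{eq:iso} gives
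$$\iint_0^\tau|b_y(s)|^2\,ds\,d\mu(y)\le v(K)\,\tau .$$
By the Cauchy-Schwarz inequality in $s$,
\begin{equation}\label{eq:ramp}
\|(1*b_y)(\tau)\|_{L^2(\mu)}\le\sqrt{v(K)}\;\tau,\qquad\forall\tau>0 .
\end{equation}

By Fact~\ref{fact}, $\Phi''$ is locally integrable on $[0,\infty)$ and $\Phi=\Phi''*1*1$. Also $\omega+\frac n2(1*\omega)=1$, whence $\omega*b_y=1*a_y$. It follows that
$$\omega*(\Phi''*1*b_y)=\Phi''*1*1*a_y=\Phi*a_y=\omega*(q*a_y).$$
Convolution with $\omega$ is injective, since $h=(\omega*h)'+\frac n2\,\omega*h$. So the continuous functions $q*a_y$ and $\Phi''*(1*b_y)$ coincide. As $\Phi''\ge0$, Minkowski's inequality and~\eqref{eq:ramp} yield
\[
\|(q*a_y)(u)\|_{L^2(\mu)}\le\sqrt{v(K)}\int_0^u\Phi''(u-\tau)\,\tau\,d\tau=\sqrt{v(K)}\;\Phi(u).\qedhere
\]
\end{proof}

\section{Blaschke-Santal\'o inequality for every kernel}

By~\eqref{eq:polar}, the image of Lebesgue measure on $K\times K^\circ$ under $(x,y)\mapsto x\cdot y$ has an even density $D_K$, supported in $[-1,1]$ and given by
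\begin{equation}\label{eq:density}
D_K(t)=n\,\vol(B)\int_{\partial K^\circ}\int_t^1m_y(t/r)\,r^{n-2}\,dr\,d\mu(y),\qquad0<t<1 .
\end{equation}
It is continuous on $(0,1)$, and unchanged when $K$ is replaced by a linear image.

\begin{theorem}\label{th:main}
For every symmetric convex body $K\subset\R^n$ and every $t\in(0,1)$,
\begin{equation}\label{eq:point}
D_K(t)\le\sqrt{P(K)}\;D_B(t)\le D_B(t).
\end{equation}
In particular~\eqref{eq:main} holds for every Borel function $F\ge0$. Unless $K$ is an ellipsoid, $D_K(t)<D_B(t)$ for every $t\in(0,1)$.

If $n\neq3$, we have more precisely, for every $t\in(0,1)$,
\begin{equation}\label{eq:sections}
\int_{S^{n-1}}\vol_{n-1}\big(K\cap\{x\cdot\theta=t\,h_K(\theta)\}\big)^2\,h_K(\theta)^{2-n}\,d\sigma(\theta)\le v(K)\,m_B(t)^2 .
\end{equation}
\end{theorem}

\begin{proof}
For $y=\theta/h_K(\theta)$, the value $m_y(t)$ is $h_K(\theta)$ times the volume of the section appearing in~\eqref{eq:sections}. So that inequality can be written as
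\begin{equation}\label{eq:L2}
\int m_y(t)^2\,d\mu(y)\le v(K)\,m_B(t)^2 .
\end{equation}
For $n\ge4$ this is Proposition~\ref{prop:key}, in view of~\eqref{eq:abel}.

For $n=2$ we use the classical formula for the area swept by tangent segments. By approximation we may assume that $\partial K$ is smooth with positive curvature. Let $p(\theta)$ be the point of $\partial(tK)$ with outer normal $\theta$. It cuts the chord $K\cap\{x\cdot\theta=th_K(\theta)\}$ into two pieces, of lengths $\ell_+(\theta)$ and $\ell_-(\theta)$. Each of the maps $(\theta,s)\mapsto p(\theta)\pm s\theta^\perp$ is a bijection from $S^1\times(0,\infty)$ onto $\R^2\setminus tK$. Its Jacobian is $s$, because $p'(\theta)$ is parallel to $\theta^\perp$. Thus $\pi\int\ell_\pm^2\,d\sigma=(1-t^2)\vol(K)$, and
$$\int(\ell_++\ell_-)^2\,d\sigma\le2\int(\ell_+^2+\ell_-^2)\,d\sigma=4(1-t^2)\,v(K),$$
which is~\eqref{eq:sections}.

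For $n\ne3$, inequality~\eqref{eq:L2} and Cauchy-Schwarz give $\int m_y(s)\,d\mu(y)\le\sqrt{P(K)}\,m_B(s)$ for all $s\in(0,1)$, since $\mu$ has mass $v(K^\circ)$. Inserting this in~\eqref{eq:density} proves the first inequality in~\eqref{eq:point}.

For $n=3$ we integrate in $r$ first. By~\eqref{eq:abel}, with $t=e^{-u}$,
$$\int_t^1m_y(t/r)\,r^{n-2}\,dr=c_n\,t^{\frac n2-1}\,(\omega*\kappa*a_y)(u)=c_n\,t^{\frac n2-1}\,(q*a_y)(u),$$
and the same holds for $B$ with $\omega$ in place of $a_y$. Proposition~\ref{prop:key} and Cauchy-Schwarz again give the first inequality in~\eqref{eq:point}.

It remains to see that $P(K)<1$ unless $K$ is an ellipsoid. This is classical, and here is the argument of~\cite{BK} in our notation. By~\eqref{eq:marg},
$$\vol(K)^2=\Big(\int_B(1_K)_y\Big)^2\le\vol(B)\,\|(1_K)_y\|_2^2 .$$
Integrating against $\mu$ and using~\eqref{eq:iso}, we get $P(K)\le1$. If equality holds, then $(1_K)_y=v(K)1_B$, and so $m_y=v(K)m_B$, for almost every $y$. The quadratic form $y\mapsto\int_K(x\cdot y)^2dx$ is then constant on $\partial K^\circ$. Hence $K^\circ$, and with it $K$, is an ellipsoid.
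\end{proof}

Let us spell out some cases. Ellipsoids are the only maximizers of
$$\int_K\int_{K^\circ}|x\cdot y|^p\,dy\,dx\quad(p>-1)\qquad\text{and of}\qquad\vol\{(x,y)\in K\times K^\circ\,;\ x\cdot y\ge t\}\quad(0\le t<1).$$
Since $\vol((K-x)^\circ)=\int_{K^\circ}(1-x\cdot y)^{-n-1}dy$, the same is true of $\int_{\lambda K}\vol((K-x)^\circ)\,dx$ for $0<\lambda<1$. This is the symmetric case of the conjecture in~\cite{Fai}.

If $X$ and $Y$ are independent and uniform on $K$ and $K^\circ$, Theorem~\ref{th:main} says that the density of $X\cdot Y$ is at most $P(K)^{-1/2}$ times the Euclidean one. Such a factor cannot be avoided. Indeed, disproving a conjecture from~\cite{Kup}, Klartag~\cite{Kla} found symmetric bodies for which $\mathbb E(X\cdot Y)^2$ stays bounded below as $n\to\infty$. On the other hand, Kuperberg~\cite{Kup} proved that $P(K)\ge2^n\binom{2n}n^{-1}\ge2^{-n}$. Moreover $B\cap\{|x_1|\ge t\}$ is covered by two half-balls of radius $\sqrt{1-t^2}$. So for every symmetric body
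$$\mathbb P(|X\cdot Y|\ge t)\le\big(2(1-t^2)\big)^{n/2},\qquad0<t<1 .$$

The moment inequalities also have a functional form, with Gaussian maximizers.

\begin{corollary}
Let $f$ be an even log-concave function with $0<\int f<\infty$. Then, for every $p>-1$,
$$\iint|x\cdot y|^p\,f(x)f^\circ(y)\,dx\,dy\le\iint|x\cdot y|^p\,e^{-(|x|^2+|y|^2)/2}\,dx\,dy ,$$
and, for every $\lambda\in(-1,1)$,
$$\iint e^{\lambda\,x\cdot y}f(x)f^\circ(y)\,dx\,dy\le\frac{(2\pi)^n}{(1-\lambda^2)^{n/2}} .$$
\end{corollary}

\begin{proof}
We follow Ball's passage from bodies to functions~\cite{Ball}. Put $s=n+p$ and $\gamma=\int_0^\infty r^{s-1}e^{-r^2/2}dr$. Let $A_f$ be the symmetric star-shaped set whose radial function is given by
$$\rho_f(\theta)^s=\gamma^{-1}\int_0^\infty r^{s-1}f(r\theta)\,dr .$$
It is bounded and contains a neighborhood of $0$, and it equals $B$ when $f=e^{-|\cdot|^2/2}$. As $f$ is even, $f(r\theta)f^\circ(r'\theta')\le e^{-rr'|\theta\cdot\theta'|}$. The Pr\'ekopa-Leindler inequality in the variables $\log r$ and $\log r'$ then gives $\rho_f(\theta)\rho_{f^\circ}(\theta')\,|\theta\cdot\theta'|\le1$. Hence $A_f\subset K$ and $A_{f^\circ}\subset K^\circ$, where $K$ is the closed convex hull of $A_f$. In polar coordinates,
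$$\iint|x\cdot y|^pf(x)f^\circ(y)\,dx\,dy=(s\gamma)^2\int_{A_f}\int_{A_{f^\circ}}|x\cdot y|^p\,dy\,dx,$$
so the first inequality follows from Theorem~\ref{th:main}. For the second, evenness lets us replace the exponential by $\cosh(\lambda\,x\cdot y)$, and we sum the inequalities for $p=0,2,4,\dots$
\end{proof}

We turn to kernels of arbitrary sign. For a bounded Borel function $F:[-1,1]\to\C$, define
$$T_F^K:L^2(K)\to L^2(K^\circ),\qquad T^K_Ff(y)=\int_KF(x\cdot y)f(x)\,dx .$$
Theorem~\ref{th:main}, applied to $|F|^2$, says that ellipsoids maximize the Hilbert-Schmidt norm of $T_F^K$. They maximize its operator norm as well.

\begin{theorem}\label{th:op}
Let $K\subset\R^n$ be a symmetric convex body.
\begin{enumerate}
\item[(i)] For every bounded Borel function $F:[-1,1]\to\C$, we have $\|T_F^K\|\le\|T_F^B\|$.
\item[(ii)] Let $a,b:(0,\infty)\to[0,\infty]$ be Borel functions, with $a$ nonincreasing. If
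$$\int a(\|x\|_K)\,|f(x)|^2\,dx\le\int b(\|\xi\|_{K^\circ})\,|\hat f(\xi)|^2\,d\xi,\qquad\forall f\in L^2(\R^n),$$
holds with $B$ in place of $K$, then it holds for $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $f\in L^2(K)$, so that $f_y\in L^2(B)$ for almost every $y$. By~\eqref{eq:marg}, for $0<r<1$,
$$T_F^Bf_y(r\theta)=\int F(rs)\,R_\theta f_y(s)\,ds=T_F^Kf^+(ry)+\sqrt n\,\theta_1\,T_F^Kf^-(ry).$$
The function $T_F^Kf^+$ is even and $T_F^Kf^-$ is odd. Integrating in $\theta$, $r$ and $y$, and using~\eqref{eq:polar} and~\eqref{eq:iso}, we obtain
$$\|T_F^Kf\|_2^2=\int\|T_F^Bf_y\|_2^2\,d\mu(y)\le\|T_F^B\|^2\int\|f_y\|_2^2\,d\mu(y)=\|T_F^B\|^2\,\|f\|_2^2 .$$

(ii) Fix $\lambda>0$ and let $g=f\,1_{\R^n\setminus\lambda K}$. By Proposition~\ref{prop:iso}, $f_y=g_y$ outside $\lambda B$, so $\iint_{|x|>\lambda}|f_y|^2\,dx\,d\mu\le\|g\|_2^2$. Subtracting this from~\eqref{eq:iso} gives
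$$\int_{\lambda K}|f|^2\le\iint_{\lambda B}|f_y|^2\,dx\,d\mu(y).$$
Integrating over the level sets of $a$, we deduce that $\int a(\|x\|_K)|f|^2\le\iint a(|x|)|f_y|^2\,dx\,d\mu$. It remains to apply the Euclidean inequality to each $f_y$, and then~\eqref{eq:weight}.
\end{proof}

For $F=1$, part (i) is~\eqref{eq:BS}. For $F(t)=t$, it bounds the largest eigenvalue of the product of the inertia matrices of $K$ and $K^\circ$, which is the directional form of Ball's conjecture obtained in~\cite{BPS}. For $F(t)=e^{-ict}$, it says that the largest proportion of $\|\hat f\|_2^2$ that a function supported in $K$ can place in $cK^\circ$ is greatest for ellipsoids, whatever $c>0$.

Part (ii) carries Euclidean uncertainty principles over to arbitrary norms with no loss in the constant. For instance, the inequality of Herbst~\cite{Her} becomes, for $0<\alpha<n/2$,
$$\int\|\xi\|_{K^\circ}^{2\alpha}\,|\hat f(\xi)|^2\frac{d\xi}{(2\pi)^n}\ \ge\ 4^\alpha\,\frac{\Gamma(\frac{n+2\alpha}4)^2}{\Gamma(\frac{n-2\alpha}4)^2}\int\frac{|f(x)|^2}{\|x\|_K^{2\alpha}}\,dx .$$

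\section{Remarks on Grassmannians and on the non-even case}

An isometric convolution on the half-line corresponds, under the Laplace transform, to a function that is bounded and holomorphic in a half-plane and isometric on its boundary. In this form the argument applies to subspaces of any dimension.

Let $G_{n,k}$ be the Grassmannian of $k$-dimensional subspaces of $\R^n$, with its invariant probability. Write $\cos(E,E')=|\xi_E\cdot\xi_{E'}|$, where $\xi_E\in\Lambda^k\R^n$ is a unit $k$-vector representing $E$. We use the following result of \'Olafsson and Pasquale~\cite{OP}. For $k\le n/2$, the space $L^2(G_{n,k})$ is the orthogonal sum of $O(n)$-invariant subspaces $\mathcal H_m$, indexed by integers $m_1\ge\dots\ge m_k\ge0$. For $p\ge0$, the operator with kernel $\cos(E,E')^p$ acts on $\mathcal H_m$ as multiplication by $c(p)\,\beta_m(p+\frac n2)$, where $c(p)=\int\cos(E,E')^p\,dE'$ and
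\begin{equation}\label{eq:blaschke}
\beta_m(z)=\prod_{j=1}^k\ \prod_{i=0}^{m_j-1}\frac{z-z_{ij}}{z+z_{ij}},\qquad z_{ij}=\frac n2-j+1+2i>0 .
\end{equation}

\begin{theorem}
Let $1\le k\le n-1$, and let $f,g\ge0$ be integrable Borel functions on $G_{n,k}$ such that $f(E)\,g(E')\cos(E,E')^n\le1$ for all $E,E'$. Then
$$\int_{G_{n,k}}f\ \int_{G_{n,k}}g\le1 .$$
\end{theorem}

\begin{proof}
Passing to orthogonal complements, we may assume $k\le n/2$. By truncation we may assume $f,g\le C$, with $C\ge1$. Put $I=\int f\int g$. For ${\rm Re}\,z\ge0$, let $U_z$ act on each $\mathcal H_m$ as multiplication by $\beta_m(z)$. By~\eqref{eq:blaschke}, $U_z$ is a contraction of $L^2$. The function
$$\Psi(z):=\int g^{\frac12+\frac zn}\;U_z\big(f^{\frac12+\frac zn}\big)$$
is holomorphic for ${\rm Re}\,z>0$ and continuous for ${\rm Re}\,z\ge0$. By Cauchy-Schwarz, $|\Psi(z)|\le\sqrt I\;C^{2{\rm Re}\,z/n}$. For real $z=p+n/2$ with $p\ge0$, the assumption gives
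$$0\le\Psi(z)=\frac1{c(p)}\iint f(E)g(E')\,\big(f(E)g(E')\cos(E,E')^n\big)^{p/n}\,dE\,dE'\le\frac I{c(p)},$$
and $\Psi(n/2)=I$.

Fix $\eta>0$. Since $c(p)^{1/p}\to1$ as $p\to\infty$, the function $e^{-\eta z}\Psi(z)$ is bounded on the positive real axis. It is bounded by $\sqrt I$ on the imaginary axis, and it has at most exponential growth. By the Phragm\'en-Lindel\"of principle it is bounded in each of the two quadrants, and hence it is bounded by $\sqrt I$ in the half-plane. Taking $z=n/2$ and letting $\eta\to0$, we get $I\le\sqrt I$.
\end{proof}

Equality holds for $f=g=1$. For $k=1$, the choice $f=\|\cdot\|_K^{-n}$ and $g=\|\cdot\|_{K^\circ}^{-n}$ returns~\eqref{eq:BS}. For general $k$, any pair of dual norms on $\Lambda^k\R^n$ satisfies
$$\int_{G_{n,k}}\|\xi_E\|^{-n}\,dE\ \int_{G_{n,k}}\|\xi_E\|_*^{-n}\,dE\le1 .$$

We end with the role of symmetry. If $K$ contains $0$ in its interior and $K\neq-K$, then $x\cdot y<-1$ on a subset of $K\times K^\circ$ of positive measure, so~\eqref{eq:main} fails as stated. We do not know whether $D_K(t)\le D_B(t)$ remains true for $t>0$ when the origin is the Santal\'o point of $K$. In the symmetric case, we have not decided whether the refinement~\eqref{eq:sections} holds in dimension three, where $\omega*\kappa$ is not convex.

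\section*{Appendix: proof of Fact~\ref{fact}}

Let $n\ge3$ and $\nu=(n-1)/2$. Since $e^{nu/2}\kappa(u)=e^{2u}(e^{2u}-1)^{\nu-1}$, we have
$$(\omega*\kappa)(u)=\frac{e^{-nu/2}\,(e^{2u}-1)^\nu}{n-1}=\frac{e^{-u/2}\,(2\sinh u)^\nu}{n-1}.$$

If $n\ge4$, this function is $\Phi$, and $\nu\ge3/2$. So $\Phi(0^+)=\Phi'(0^+)=0$. With $w=\coth u$,
$$\frac{\Phi''}{\Phi}=\Big(\nu w-\frac12\Big)^2-\nu(w^2-1)=\nu\big((\nu-1)w^2-w+1\big)+\frac14\ge\nu\Big(\frac{w^2}2-w+1\Big)>0 .$$

If $n=3$, then $(\omega*\kappa)(u)=\frac12(e^{u/2}-e^{-3u/2})$. One more convolution with $\omega$ gives
$$\Phi(u)=\frac14\big(e^{u/2}-e^{-3u/2}\big)-\frac u2\,e^{-3u/2}.$$
Thus $\Phi(0)=\Phi'(0)=0$ and
$$\Phi''(u)=\frac{e^{-3u/2}}{16}\,\big(e^{2u}+15-18u\big).$$
The last factor is smallest when $e^{2u}=9$, where it equals $24-9\log9>0$. \qed

\end{document}
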